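\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathtools}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\DIFF}{\mathfrak{D}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\Eff}{\mathrm{Eff}}
\newcommand{\Mov}{\mathrm{Mov}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
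\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Differentiating modular forms along subvarieties]{Differentiating Siegel modular forms along subvarieties\\ and the higher moving slopes of $\calA_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Grushevsky, Ibukiyama, Mondello and Salvati Manni bound the moving slope of $\calA_g$ by differentiating a Siegel modular form along its zero divisor. We construct operators that do this in every codimension and for every multiplicity, and we show that they need no non-degeneracy hypothesis along a Hodge generic subvariety. We deduce that there is an absolute constant $C$ such that, for large $g$, the common zero locus of the cusp forms of slope at most $C/g$ has codimension exactly $g-1$. Both the codimension and the order of magnitude of the slope are optimal. Any codimension $c$ with $g-c\to\infty$ is already reached at $(1+o(1))$ times the effective slope.
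\end{abstract}

\maketitle

\section{Introduction}

\subsection{The effective and moving slopes}
Let $\calA_g=\Sp(2g,\ZZ)\backslash\HH_g$ be the moduli space of complex principally polarized abelian varieties of dimension $g\geq 2$, and let $N=g(g+1)/2$ be its dimension. A non-zero Siegel cusp form $F$ of weight $a$ and vanishing order $b$ at the boundary has {\em slope} $s(F)=a/b$. The {\em effective slope} $s_\Eff(\calA_g)$ is the infimum of these numbers. The {\em moving slope} $s_\Mov(\calA_g)$ is the infimum of the slopes of linear systems without fixed divisor.

The order of magnitude of the effective slope is known:
\begin{equation}\label{eq:BG}
(1+o(1))\frac{2\pi^2e}{g}\leq s_\Eff(\calA_g)\leq (1+o(1))\frac{4\pi^2e}{g}\,.
\end{equation}
The upper bound comes from Tai's dimension count \cite{tai}, and the lower bound is a recent result of Bakker and Grushevsky \cite[Theorem 1.2]{BG}.

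\subsection{The higher moving slopes}
Let $B(s)\subseteq\calA_g$ be the common zero locus of all cusp forms of slope at most $s$. For $0\leq c\leq N$ we define the {\em $c$-th moving slope} as
\[
s^{(c)}(\calA_g)\coloneqq\inf\{s\colon \codim B(s)>c\}\,.
\]
Filtering divisor classes by the codimension of their base locus is standard, see for instance \cite{payne}. The sequence $s^{(c)}$ is non-decreasing, and it begins with $s^{(0)}=s_\Eff$ and $s^{(1)}=s_\Mov$.

Forms of slope less than $12$ vanish on $\calA_1\times\calA_{g-1}$, which has codimension $g-1$, while $B(s)$ is empty for $s>12$ by Weissauer \cite{weissauer} and Shepherd-Barron \cite{sb}. Hence $s^{(c)}=12$ for $c\geq g-1$. A dimension count produces many forms of slope $O(1/g)$, but does not say where they vanish. For $2\leq c\leq g-2$ we are not aware of an earlier upper bound for $s^{(c)}(\calA_g)$ that tends to zero with $g$.

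\subsection{Context}
The main theorem of \cite{GIMS} attaches to a form $F$ of weight $a\geq g/2$ and vanishing order $b$ a form of weight $ga+2$ and vanishing order at least $gb$, which agrees with $\det(\pa F)$ on $\{F=0\}$. This gives
\begin{equation}\label{eq:GIMS}
s_\Mov(\calA_g)\leq\frac ab+\frac{2}{gb}
\end{equation}
when $F$ has minimal slope and satisfies Condition $(\star)$ of \cite{GIMS}, namely that $\det(\pa F)$ is non-zero on each component of $\{F=0\}$. The condition is checked in \cite{GIMS} for the theta-null and Andreotti--Mayer divisors. Wang \cite{wang} checked it for the weight $14$ form in genus $6$, in his work proving that $\calA_6$ has Kodaira dimension zero.

This construction only sees simple zeros along a divisor. To go further one needs operators that extract higher derivatives, a substitute for Condition $(\star)$, and a bound for the multiplicity of a modular form along a subvariety. We provide all three. The general plan of playing differentiation against multiplicity estimates is that of Ein, K\"uchle and Lazarsfeld \cite{EKL}.

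\subsection{Main results}
Let $S=\Sym^2\CC^g$ be the space of symmetric $g\times g$ matrices. The derivatives of order $m$ of a function $F$ on $\HH_g$ form a function $\pa^mF$ with values in $\Sym^mS$. A {\em covariant of degree $n$} is a $\GL(g,\CC)$-equivariant homogeneous polynomial map of degree $n$ from $\Sym^mS$ to a polynomial representation $\rho$.

\begin{mainthm}\label{thm:operator}
Let $a\geq g/2$ and $m\geq1$ be integers, and let $P$ be a covariant of $\Sym^mS$ of degree $n$ with values in $\rho$. Assume that $n>N$, or that $m=1$ and $n\geq2$. There is a differential operator $\DIFF_{P,a}$, homogeneous of degree $n$ and with constant coefficients, such that for every Siegel modular form $F$ of weight $a$ and vanishing order $b$:
\begin{itemize}
\item[(i)] $\DIFF_{P,a}(F)$ is a Siegel modular form of weight $\det^{na}\otimes\rho$ and vanishing order at least $nb$;
\item[(ii)] $\DIFF_{P,a}(F)=P(\pa^mF)$ at every point where $F$ has multiplicity at least $m$.
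\end{itemize}
\end{mainthm}

The main theorem of \cite{GIMS} is the case $m=1$, $P=\det$.

A subvariety of $\calA_g$ is {\em Hodge generic} if it lies in no proper special subvariety. This is automatic in codimension at most $g-2$. For $1\leq c\leq N$ we put
\[
r(c)\coloneqq g-\max\Big\{k\geq 0\colon \tbinom{k+1}{2}<c\Big\}>g-\sqrt{2c}\,.
\]

\begin{mainthm}\label{thm:rank}
Let $Z\subset\calA_g$ be an irreducible Hodge generic subvariety of codimension $c\geq 1$. At a general point of $Z$, every non-zero conormal vector is a symmetric matrix of rank at least $r(c)$.
\end{mainthm}

For divisors this is Condition $(\star)$. The bound is attained by the Jacobian locus for $g\geq4$, where $r(c)=4$. Together the two theorems extend \eqref{eq:GIMS} to all codimensions and multiplicities.

\begin{maincor}\label{cor:slope}
Let $Z\subset\calA_g$ be an irreducible Hodge generic subvariety of codimension $c\geq1$. Let $F$ be a non-zero cusp form of weight $a$, vanishing order $b$, and multiplicity $m$ along $Z$. For every $\ep>0$ there is a cusp form $G$ that does not vanish identically on $Z$ and satisfies
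\[
s(G)\leq\frac ab+\frac{2m}{r(c)\,b}+\ep\,.
\]
\end{maincor}

We then bound $m/a$ in two ways, and obtain our main application.

\begin{mainthm}\label{thm:moving}
The higher moving slopes satisfy the following bounds.
\begin{itemize}
\item[(i)] For $1\leq c\leq g-6$,
\[
s^{(c)}(\calA_g)\leq\Big(1+\frac{12}{g-5-c}\Big)\Big(1+\frac{24}{g-4}\Big)^{\lfloor\log_2c\rfloor}s_\Eff(\calA_g)\,.
\]
\item[(ii)] There is an absolute constant $C$ such that $s^{(g-2)}(\calA_g)\leq C\,s_\Eff(\calA_g)$ for all $g\geq2$.
\end{itemize}
\end{mainthm}

In view of \eqref{eq:BG}, this determines the order of magnitude of every $s^{(c)}$.

\begin{maincor}\label{cor:jump}
There are absolute constants $C_1,C_2>0$ such that
\[
\frac{C_1}{g}\leq s^{(c)}(\calA_g)\leq\frac{C_2}{g}\quad\text{for }c\leq g-2,\qquad\text{whereas}\qquad s^{(c)}(\calA_g)=12\quad\text{for }c\geq g-1\,.
\]
Moreover $s^{(c)}(\calA_g)/s_\Eff(\calA_g)\to1$ whenever $g-c\to\infty$.
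\end{maincor}

The table summarizes the situation for large $g$.
\begin{center}
\begin{tabular}{c|c}
range of $c$ & $s^{(c)}(\calA_g)$\\ \hline
$c\leq g/2$ & $\big(1+O(\log g/g)\big)\,s_\Eff$\\
$g-c\to\infty$ & $(1+o(1))\,s_\Eff$\\
$c\leq g-2$ & of order $1/g$\\
$c\geq g-1$ & $12$
\end{tabular}
\end{center}

We do not know whether the ratio $s^{(c)}/s_\Eff$ tends to $1$ when $g-c\geq 2$ stays bounded. The content of Theorem \ref{thm:moving} lies in the range $c\geq2$: for $c=1$ it does not improve on \eqref{eq:GIMS}, and it gives no new bound for the moving slope of $\calA_5$ or $\calA_6$.

\subsection{Structure of the paper}
Section \ref{sec:prelim} fixes the notation. Theorem \ref{thm:rank} is proved in Section \ref{sec:rank}, and Corollary \ref{cor:slope} is derived from Theorems \ref{thm:operator} and \ref{thm:rank} in Section \ref{sec:slope}. The two multiplicity estimates come from lower bounds for the canonical class (Section \ref{sec:canonical}) and for the degree (Section \ref{sec:degree}) of a subvariety of small codimension. Section \ref{sec:moving} combines them to prove Theorem \ref{thm:moving} and Corollary \ref{cor:jump}. The proof of Theorem \ref{thm:operator} is independent of the rest, and is given in Section \ref{sec:operator}.

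\section{Siegel modular forms and subvarieties of $\calA_g$}\label{sec:prelim}

\subsection{Modular forms and their derivatives}
A modular form of weight $\det^a\otimes\rho$ is a holomorphic function on $\HH_g$ that satisfies $F(\gamma\tau)=\det(C\tau+D)^a\rho(C\tau+D)F(\tau)$ for all $\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ in $\Sp(2g,\ZZ)$, or in a specified subgroup. Its Fourier expansion $\sum a(T)\exp(2\pi i\tr T\tau)$ runs over positive semidefinite matrices $T$, and its vanishing order is the least entry $T_{gg}$ that occurs.

The group $\GL(g,\CC)$ acts on $S$ by $\xi\mapsto A\xi A^t$, and we identify $\xi\in S$ with the covector $\tr(\xi\,d\tau)$. We write $\pa=\big(\frac{1+\delta_{ij}}2\frac{\pa}{\pa\tau_{ij}}\big)$. Then $\pa^m$ is the operator with constant coefficients that multiplies $\exp(\tr R\tau)$ by $R^m\in\Sym^mS$. Multiplicities and conormal spaces are always computed on $\HH_g$. If $F$ has multiplicity $m$ along $Z$, and $V\subset S$ is the conormal space at a general point $\tau$ of $Z$, then $\pa^mF(\tau)$ is a non-zero element of $\Sym^mV$.

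\subsection{A level cover and its compactification}\label{sec:level}
Let $X=\Gamma(3)\backslash\HH_g$, where $\Gamma(3)$ is the principal congruence subgroup of level $3$. We fix a smooth projective toroidal compactification $\ov X$ whose boundary $D$ has simple normal crossings. Let $\EE$ be the Hodge bundle on $\ov X$, let $\calL=\det\EE$, and let $\lambda=c_1(\calL)$. The following facts are standard.
\begin{itemize}
\item $K_{\ov X}=(g+1)\lambda-D$, and $\lambda$ is pulled back from an ample class on the Satake compactification, whose boundary has dimension $N-g$.
\item $\lambda$ is the sum of an ample $\QQ$-divisor and an effective $\QQ$-divisor supported on $D$, and $\EE$ is nef \cite{kawamata81}.
\item The integral over a closed subvariety $Z\subset X$ of a polynomial in the Chern forms of the Hodge metric equals the corresponding Chern number on the closure $\ov Z\subset \ov X$ \cite{mumford}.
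\end{itemize}
The Chern form $\omega$ of $\calL$ is a complete K\"ahler form on $X$. For $Z\subset X$ of dimension $d$ we put
\[
\deg Z\coloneqq\lambda^d\cdot\ov Z=\int_Z\omega^d,\qquad\vol Z\coloneqq\deg Z/d!\,.
\]

\subsection{Hodge generic subvarieties}\label{sec:generic}
A very general point of an irreducible Hodge generic subvariety is Hodge generic. Since $\Sp(2g)$ is almost simple, a weakly special subvariety through such a point is either that point or the whole space.

Special subvarieties are totally geodesic, and a proper totally geodesic submanifold of $\HH_g$ has real codimension at least $2g-2$ (see \cite{BO}). So every subvariety of codimension at most $g-2$ is Hodge generic.

\subsection{First properties of the higher moving slopes}
\begin{lm}\label{lm:first}
We have $s^{(0)}=s_\Eff$, $s^{(1)}=s_\Mov$, and $s^{(c)}=12$ for $c\geq g-1$. If $s>s^{(c)}$, there are finitely many cusp forms of one and the same weight and of slope at most $s$ whose common zero locus has codimension greater than $c$.
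\end{lm}
\begin{proof}
The first equality is the definition, and clearly $s^{(1)}\leq s_\Mov$. A form of slope at most $s$ has a prime factor of slope at most $s$. So if $B(s)$ contains no divisor, there are two distinct prime divisors of slope at most $s$, and hence $s_\Mov\leq s$ (see \cite[Section 2]{GIMS}).

A form of slope less than $12$ restricts on each $\{\tau'\}\times\HH_1$ to an elliptic modular form of weight $a$ that vanishes at the cusp to order more than $a/12$. It therefore vanishes on $\HH_{g-1}\times\HH_1$. On the other hand $B(s)=\emptyset$ for $s>12$ by \cite{sb}.

For the last claim, choose finitely many forms of slope at most $s$ that cut out $B(s)$, and raise them to suitable powers.
\end{proof}

\section{Ranks of conormal vectors}\label{sec:rank}

Let $\calH$ be the first de Rham cohomology bundle on $X$, so that $T^*X=\Sym^2\EE\subset\Sym^2\calH$. Put $G=\Sp(2g,\CC)$, and let $\mathrm{Fr}\to X$ be the algebraic $G$-bundle of symplectic frames of $\calH$. The standard flat frame over $\HH_g$ maps $\HH_g$ onto a leaf $\Sigma\subset\mathrm{Fr}$. We use the Ax--Schanuel theorem with derivatives, which goes back to Mok, Pila and Tsimerman \cite{MPT}, in the following form.

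\begin{thm}[\cite{BCFN,BT}]\label{thm:AS}
Let $Y\subset\mathrm{Fr}$ be an algebraic subvariety, and let $U$ be an irreducible analytic germ in $Y\cap\Sigma$. If $\dim Y<\dim U+\dim G$, then the projection of $U$ lies in a proper weakly special subvariety of $X$.
\end{thm}

In the flat frame, the inclusion $T^*X\subset\Sym^2\calH$ is given by
\[
\Phi\colon T^*\HH_g=\HH_g\times S\longrightarrow\Sym^2\CC^{2g},\qquad\Phi(\tau,\xi)=\begin{pmatrix}\tau\\1\end{pmatrix}\xi\begin{pmatrix}\tau&1\end{pmatrix}.
\]
Under a $G$-equivariant identification of $\Sym^2\CC^{2g}$ with the dual of the Lie algebra of $G$, this is the moment map for the action of $G$ on the cotangent bundle of the Lagrangian Grassmannian.

For $1\leq p\leq g$, the covectors of rank $p$ on the Lagrangian Grassmannian form one $G$-orbit. Its image is the coadjoint orbit $\calO_p$ of symmetric tensors of rank $p$ with isotropic image. Choosing first the image and then the tensor, we find
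\[
\dim\calO_p=p(2g-p)-\tbinom p2+\tbinom{p+1}2=2\Big(N-\tbinom{g-p+1}2\Big).
\]
On a single orbit of a Hamiltonian action, the symplectic form is the pullback of the Kirillov--Kostant form by the moment map. Hence the restriction of $\Phi$ to an isotropic submanifold made of covectors of rank $p$ has differential of rank at most $\frac12\dim\calO_p$.

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Replace $Z$ by a component of its preimage in $X$. The conormal bundle of the smooth locus of $Z$ is Lagrangian in $T^*X$. Let $W$ be an irreducible component of the locus of conormal vectors of rank $p\geq1$, and assume that $W$ dominates $Z$. We must show that $p\geq r(c)$.

Choose a smooth point of $W$ that lies over a Hodge generic point, and near which the differential of $\Phi$ on a local lift of $W$ has constant rank $\ell$. As $W$ is isotropic, $\ell\leq\frac12\dim\calO_p$. Let $\xi_0$ be the value of $\Phi$ at this point. The fiber of $\Phi|_W$ through the point has dimension $\dim W-\ell$. It projects isomorphically to a germ $U\subset\HH_g$, because $\Phi(\tau,\cdot)$ is linear and injective.

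Let $Y\subset\mathrm{Fr}$ be the set of frames that carry $\xi_0$ to a point of $W$. It is algebraic, and the fibers of $Y\to W$ are cosets of the stabilizer of $\xi_0$. Thus
\[
\dim Y=\dim W+\dim G-\dim\calO_p<\dim W-\ell+\dim G=\dim U+\dim G\,.
\]
The copy of $U$ in $\Sigma$ lies in $Y$. By Theorem \ref{thm:AS} and Section \ref{sec:generic}, $U$ is a point. Therefore $\dim W=\ell\leq N-\binom{g-p+1}2$.

Since $W$ is stable under scaling and dominates $Z$, we also have $\dim W\geq N-c+1$. Hence $\binom{g-p+1}2<c$, which says that $p\geq r(c)$.
\end{proof}

\section{Moving a modular form off a subvariety}\label{sec:slope}

The tensor $\pa^mF$ may be unstable, in which case no scalar covariant detects it. The bound on ranks lets us make it semistable by adding a controlled amount of an auxiliary tensor.

\begin{lm}\label{lm:GIT}
Let $V\subset S$ be a subspace whose non-zero elements have rank at least $r$, and let $0\neq f\in\Sym^mV$. Let $k>g$, and let $h\in\Sym^k\CC^g$ define a smooth hypersurface in the dual projective space. Put $n_1=r(k-g)$ and $n_2=2m(g-r)$. Then $f^{n_1}\otimes h^{n_2}$ is semistable for $\SL(g,\CC)$.
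\end{lm}
\begin{proof}
Take a one-parameter subgroup, with eigenbasis $e_1,\dots,e_g$ and weights $w_1\geq\dots\geq w_g$ of sum zero. Write $\wt$ for the least weight occurring in a non-zero tensor. By the Hilbert--Mumford criterion we need $n_1\wt(f)+n_2\wt(h)\leq0$.

A non-zero $\xi\in V$ has a non-zero $r\times r$ minor, and so
\[
r\wt(\xi)\leq2(w_1+\dots+w_r)\leq-2(g-r)w_g\,.
\]
Choose a basis of $V$ whose parts of least weight are linearly independent. The monomials in this basis have the same property, and therefore $\wt(f)\leq-2m(g-r)w_g/r$.

By smoothness, $h$ contains a monomial $e_g^{k-1}e_j$. Since $w_j\leq-(g-1)w_g$, we get $\wt(h)\leq(k-g)w_g$. With the coefficients $n_1$ and $n_2$, the two bounds add up to zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:slope}]
We may assume $m\geq1$ and, after replacing $F$ by a power, $a\geq g/2$. Put $r=r(c)$. Let $\tau\in\HH_g$ lie over a general point of $Z$, and let $f=\pa^mF(\tau)$. By Theorem \ref{thm:rank}, Lemma \ref{lm:GIT} applies to $f$.

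Fix a rational number $\eta>0$. By Section \ref{sec:level}, for all sufficiently large and divisible $k$ the bundle $\Sym^k\EE\otimes\calL^{\eta k}$ is generated over $X$ by its global sections. A general section $H$ is a modular form for $\Gamma(3)$, and its finitely many translates $H_\gamma$, for $\gamma\in\Gamma(3)\backslash\Sp(2g,\ZZ)$, all define smooth hypersurfaces at $\tau$.

The finitely many tensors $f^{n_1}\otimes H_\gamma(\tau)^{n_2}$ are semistable. So there is an invariant polynomial, homogeneous of some degree $e>N$, that is non-zero at all of them. Put $n=en_1$. The value of this invariant at $f^{n_1}\otimes h^{n_2}$ can be written as $I(f^n,h)$, where $I$ is linear in $f^n\in\Sym^n(\Sym^mS)$ and has degree $en_2$ in $h$. Under $\GL(g,\CC)$ it transforms by $\det^v$, where $gv=2mn+ken_2$.

Apply Theorem \ref{thm:operator} to the covariant $P(f)=f^n$, and set
\[
G\coloneqq\prod_\gamma I\big(\DIFF_{P,a}(F),H_\gamma\big).
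\]
This is a scalar modular form for $\Sp(2g,\ZZ)$, and $G(\tau)\neq0$. Each factor has weight $na+en_2\eta k+v$ and vanishing order at least $nb$. Hence
\[
b\cdot s(G)\leq a+\frac{2m}g+\Big(\eta+\frac1g\Big)\frac{2m(g-r)}{r}\cdot\frac k{k-g}\,.
\]
As $k\to\infty$ and $\eta\to0$, the right-hand side tends to $a+2m/r$.
\end{proof}

\section{The canonical class of a subvariety}\label{sec:canonical}

In this section we show that a subvariety of small codimension is far from being totally geodesic, and that this forces its canonical class to be large. The method is an integral formula of the kind introduced by Simons \cite{simons}; see \cite{EM} for other gap phenomena in bounded symmetric domains. Put
\[
w(c)\coloneqq\frac{c\,(g-5-c)}{2g}\,.
\]

\begin{prop}\label{prop:canonical}
Let $Z\subset X$ be an irreducible closed subvariety of dimension $d$ and codimension $1\leq c\leq g-6$, and let $\widetilde Z$ be a resolution of $\ov Z$. Then
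\[
K_{\widetilde Z}\cdot\lambda^{d-1}\geq\big(g+1+w(c)\big)\deg Z\,.
\]
\end{prop}

\subsection{The curvature tensor}
In the bounded realization of $\HH_g$, the form $\omega$ is $\frac i{2\pi}\pa\bar\pa$ of $-\log\det(1-z\bar z)$. Each tangent space is thus identified, up to the action of $\Un(g)$, with $S$ and its Hermitian product $\langle x,y\rangle=\tr(x\bar y)$. The curvature is the parallel tensor given by $[\nabla_{\bar y},\nabla_x]z=\{x,y,z\}$, where
\[
\{x,y,z\}\coloneqq x\bar yz+z\bar yx\,,\qquad R(x,y,z,t)\coloneqq\langle\{x,y,z\},t\rangle=2\tr(x\bar yz\bar t)\,.
\]
Below, a sum over a subspace means a sum over an orthonormal basis of it. We have $R(x,x,z,z)\geq0$ and $\sum_{z\in S}R(x,x,z,z)=(g+1)|x|^2$.

Define a Hermitian operator $\calR$ on $S\otimes S$ by $\langle\calR(x\otimes z),y\otimes t\rangle=R(x,y,z,t)$. It vanishes on $\Lambda^2S$. On $\Sym^2S$, the operator $\calR+1$ is three times the symmetrization of all four indices. So the eigenvalues of $\calR$ on $\Sym^2S$ are $2$ and $-1$, and
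\begin{equation}\label{eq:R}
\calR\leq2,\qquad\calR^2=\calR+1+\mathrm{swap}\quad\text{on }S\otimes S\,.
\end{equation}

For an orthogonal decomposition $S=\calT\oplus\calN$ we put
\[
\alpha\coloneqq\sum_{x,y,z\in\calT,\ t\in\calN}|R(x,y,z,t)|^2,\qquad\beta\coloneqq\sum_{x\in\calT,\ t\in\calN}R(x,x,t,t)\,.
\]

\begin{lm}\label{lm:linear}
If $g\geq3$ and $\dim\calN=c$, then $\frac12\alpha-\beta\geq N\,w(c)$.
\end{lm}
\begin{proof}
Let $M=\sum_{t\in\calN}t\bar t$ and $\mu=\tr M^2$. Then $\sum_{x,t\in\calN}R(x,x,t,t)=2\mu$, and so $\beta=c(g+1)-2\mu$.

{\em Step 1: we show that $\mu\leq c(c+3)/4$.} We may assume that $M$ is diagonal, with entries $p_1\geq\dots\geq p_g$. The operator $x\mapsto Mx+xM$ on $S$ has eigenvalues $p_i+p_j$ for $i\leq j$, and its compression to $\calN$ has trace $2\mu$. So $2\mu$ is at most the sum of the $c$ largest eigenvalues. The corresponding set of pairs $(i,j)$ can be taken to be closed under lowering indices. Let $\delta\in\ZZ^g$ be the sum of the vectors $e_i+e_j$ over these pairs. Then $2\mu\leq\sum p_i\delta_i\leq\sqrt\mu\,|\delta|$, and it suffices to show that $|\delta|^2\leq c^2+3c$.

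By induction on $c$, it is enough to see that removing the lexicographically last pair $(i,j)$ lowers $|\delta|^2$ by at most $2c+2$. If $i<j$, then $(j,j)$ is absent. Each of the other $c-1$ vectors has scalar product at most $1$ with $e_i+e_j$, except for $2e_i$, which gives $2$. So the drop is at most $2c+2$. If $i=j$, the drop is $4i$, while $c\geq\binom{i+1}2\geq2i-1$.

{\em Step 2: we bound $\alpha$ in terms of $\mu$.} For a set $J$ of arguments of $R$, let $E_J$ be the sum of $|R|^2$ in which the arguments in $J$ run over $\calN$ and the others over $S$. By the symmetries of $R$, we have $E_{xt}=E_{zt}=E_{xy}$, and all sets of three arguments give the same sum. Inclusion--exclusion yields
\[
\alpha=E_t-E_{yt}-2E_{xy}+3E_{xyt}-E_{xyzt}\geq E_t-E_{yt}-2E_{xy}+2E_{xyzt}\,.
\]
From \eqref{eq:R} we get $\sum_{x,z\in S}|R(x,y,z,t)|^2=R(y,y,t,t)+|y|^2|t|^2+|\langle y,t\rangle|^2$. Hence
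\[
E_t=c(N+g+2),\qquad E_{yt}=2\mu+c^2+c\,.
\]
For any matrix $A$, the operator $z\mapsto Az+zA^t$ on $S$ has squared Hilbert--Schmidt norm $(g+2)\tr(AA^*)+|\tr A|^2$. Taking $A=x\bar y$ and summing gives $E_{xy}=(g+2)\mu+c$.

Finally, $E_{xyzt}$ is the squared norm of the compression of $\calR$ to $\Sym^2\calN$, which has trace $2\mu$. Applying $u^2\geq2u-1$ to its eigenvalues gives $E_{xyzt}\geq4\mu-\binom{c+1}2$. Altogether
\[
\alpha\geq c(N+g-2-2c)-(2g-2)\mu\,.
\]

Combining the two steps, we obtain
\[
\tfrac12\alpha-\beta\geq\tfrac c2(N-g-4-2c)-(g-3)\mu\geq\tfrac c4\big((g+1)(g-5-c)+6\big)\geq N\,w(c)\,.\qedhere
\]
\end{proof}

\subsection{A divergence formula}
Over the smooth locus $Z^\circ$ of $Z$, write $TX=\calT\oplus\calN$ with $\calT=TZ^\circ$. Then $\alpha$ and $\beta$ become bounded functions on $Z^\circ$. Let $\sigma\colon\Sym^2\calT\to\calN$ be the second fundamental form. We define a $(1,0)$-form $\vartheta$ on $Z^\circ$, and its divergence, by
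\[
\vartheta(y)\coloneqq\sum_{x,z\in\calT}\langle\sigma(x,z),\{x,y,z\}\rangle\,,\qquad\dv\vartheta\coloneqq\sum_{y\in\calT}(\nabla_{\bar y}\vartheta)(y)\,.
\]

\begin{lm}\label{lm:div}
The function $\dv\vartheta$ is real, it is $O(1+|\sigma|^2)$, and it satisfies $\dv\vartheta\geq\alpha-2|\sigma|^2$.
\end{lm}
\begin{proof}
Extend $\sigma$ by zero to a symmetric section of $\Hom(TX\otimes TX,TX)$ over $Z^\circ$. Let $\sigma_y^*\colon\calN\to\calT$ be the adjoint of $\sigma(y,\cdot)$. The operator $\nabla_{\bar y}$ preserves $\calT$, and for a section $t$ of $\calN$ the tangential part of $\nabla_{\bar y}t$ is $-\sigma_y^*t$. Together with the Codazzi equation this gives, for $x,y,z\in\calT$ and $t,t'\in\calN$,
\begin{gather*}
(\nabla_{\bar y}\sigma)(x,z)=\{x,y,z\}^\perp-\sigma_y^*\sigma(x,z),\\
(\nabla_{\bar y}\sigma)(t,z)=\sigma(\sigma_y^*t,z),\qquad(\nabla_{\bar y}\sigma)(t,t')=0\,.
\end{gather*}
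Since the curvature tensor is parallel, it follows that
\[
\dv\vartheta=\alpha-\sum_{x,y,z,u\in\calT}\langle\sigma(x,z),\sigma(y,u)\rangle\ov{R(x,y,z,u)}+2\sum_{x,y,z\in\calT}\langle\sigma(x,z),\{\sigma(x,y),y,z\}\rangle\,.
\]
The first sum equals $\sum_{t\in\calN}\langle\calR v_t,v_t\rangle$, where $v_t=\sum_{x,z\in\calT}\langle t,\sigma(x,z)\rangle\,x\otimes z$. By \eqref{eq:R} it is at most $2|\sigma|^2$. The second sum equals $2\sum_{x\in\calT}\tr(A_xA_x^*)\geq0$, where $A_x=\sum_{y\in\calT}\sigma(x,y)\bar y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:canonical}]
The left-hand side does not depend on the resolution. We take $\widetilde Z$ to be an isomorphism over $Z^\circ$, and such that the reduced preimage $D_Z$ of $D$ has normal crossings. Let $\kappa$ be the Chern form of $K_{Z^\circ}$. By the Gauss equation, its value on $x\in\calT$ is $\sum_{z\in\calT}\big(R(x,x,z,z)+|\sigma(x,z)|^2\big)$. Thus $\kappa\geq0$ and
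\begin{equation}\label{eq:gauss}
\kappa\wedge\omega^{d-1}=\Big(g+1+\frac{|\sigma|^2-\beta}d\Big)\omega^d\,.
\end{equation}

We first claim that
\begin{equation}\label{eq:mass}
\int_{Z^\circ}\kappa\wedge\omega^{d-1}\leq(K_{\widetilde Z}+D_Z)\cdot\lambda^{d-1}=K_{\widetilde Z}\cdot\lambda^{d-1}\,.
\end{equation}
The equality holds because $D_Z$ maps to the Satake boundary, which has dimension less than $d-1$.

For the inequality, write locally $\omega^d=e^\phi|\Omega|^2$, where $\Omega$ generates $K_{\widetilde Z}+D_Z$. The function $\phi$ is plurisubharmonic on $Z^\circ$. It is locally bounded above on $\widetilde Z$, because by the Schwarz lemma $\omega$ has at most Poincar\'e growth along $D_Z$. Hence $\kappa$ is the restriction to $Z^\circ$ of a closed positive current $\widetilde\kappa$ in the class $K_{\widetilde Z}+D_Z$.

Next write $\omega=\omega_0+dd^c\psi$, where $\omega_0\geq0$ is a smooth form in the class $\lambda$ pulled back from a projective embedding of the Satake compactification. Then $\psi\to-\infty$ at $D_Z$. Let $\chi_j$ be a smooth convex function that is the identity on $[-j,\infty)$ and is constant near $-\infty$. The form $\omega_j=\omega_0+dd^c\chi_j(\psi)$ is smooth and semipositive on $\widetilde Z$, and it equals $\omega$ where $\psi>-j$. Since $\int\widetilde\kappa\wedge\omega_j^{d-1}=(K_{\widetilde Z}+D_Z)\cdot\lambda^{d-1}$, letting $j\to\infty$ proves \eqref{eq:mass}.

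By \eqref{eq:gauss} and \eqref{eq:mass}, $\sigma$ is square-integrable. So $\vartheta\in L^2$ and $\dv\vartheta\in L^1$. There are compactly supported Lipschitz functions $0\leq\varphi_j\leq1$ on $Z^\circ$ with $\varphi_j\to1$ and $\|d\varphi_j\|_{L^2}\to0$. Indeed, at infinity one uses the completeness of $X$ and the finiteness of $\vol Z$. Near the singular locus one uses the usual logarithmic cut-off functions on $\widetilde Z\setminus D_Z$, where $\omega$ is smooth. Stokes' theorem applied to $\varphi_j\vartheta\wedge\omega^{d-1}$ gives $\int\dv\vartheta\;\omega^d=0$.

Lemmas \ref{lm:div} and \ref{lm:linear} now yield
\[
\int_{Z^\circ}(|\sigma|^2-\beta)\,\omega^d\geq\int_{Z^\circ}(\tfrac12\alpha-\beta)\,\omega^d\geq d\,w(c)\deg Z\,,
\]
and we conclude by \eqref{eq:gauss} and \eqref{eq:mass}.
\end{proof}

\begin{rem}
The proof applies to any neat level cover. A theta constant has weight $\frac12$, so in that generality the value $w(1)=\frac12-\frac3g$ is asymptotically optimal.
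\end{rem}

\subsection{The first multiplicity estimate}
We use Kawamata's subadjunction \cite{kawamata98} in the following form, which is contained in \cite[Theorem 1.1]{FH}. Let $\Delta$ be an effective $\QQ$-divisor on a smooth projective variety $Y$. Let $V$ be a log canonical center of $(Y,\Delta)$, the pair being log canonical at the generic point of $V$, and let $V^\nu$ be its normalization. Then $(K_Y+\Delta)|_{V^\nu}-K_{V^\nu}$ is pseudo-effective.

\begin{cor}\label{cor:mult1}
Let $0\leq c'<c\leq g-6$. Let $F_1,\dots,F_p$ be modular forms of weight $a$ whose common zero locus $B\subset X$ has codimension greater than $c'$. If all of them have multiplicity at least $m$ along an irreducible subvariety $Z$ of codimension $c$, then
\[
m\leq\frac{c\,a}{\min_{c'<j\leq c}w(j)}\,.
\]
\end{cor}
\begin{proof}
We may assume $m\geq1$. Fix $n>c$, and let $E\subset\ov X$ be the closure of the divisor on $X$ of a product of $n$ general linear combinations of the $F_i$. By Bertini's theorem, $E$ has simple normal crossings on $X\setminus B$.

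The log canonical threshold $\gamma$ of $E$ at the generic point of $Z$ satisfies $\gamma\leq c/(nm)<1$. So $(\ov X,\gamma E)$ has a log canonical center $\ov V$ with $Z\subseteq V\subseteq B$. Its codimension $j$ satisfies $c'<j\leq c$.

The class $K_{\ov X}+\gamma E$ differs from $(g+1+\gamma na)\lambda$ by a divisor supported on $D$, and such a divisor has zero intersection with $\lambda^{N-j-1}\cdot\ov V$. By Proposition \ref{prop:canonical} and subadjunction,
\[
\big(g+1+w(j)\big)\deg V\leq K_{\ov V^\nu}\cdot\lambda^{N-j-1}\leq(g+1+\gamma na)\deg V\,.
\]
Thus $w(j)\leq\gamma na\leq ca/m$.
\end{proof}

\section{The degree of a subvariety}\label{sec:degree}

Corollary \ref{cor:mult1} leaves out the codimensions $g-5,\dots,g-2$. For these we use a cruder estimate, which holds in the whole range. In this section $C$ denotes absolute constants, which may change from one occurrence to the next.

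\begin{prop}\label{prop:degree}
There is an absolute constant $C_0\geq1$ such that, for $g\geq100$, every irreducible closed subvariety $Z\subset X$ of codimension $1\leq c\leq g-2$ satisfies
\[
\deg Z\geq C_0^{-g}\,g^{-c}\deg X\,.
\]
\end{prop}

We will compute the cohomology class of $Z$ by averaging its normal spaces. We will then show that it has positive, and so at least unit, intersection with a compact cycle of small volume.

\subsection{The cohomology class}
Let $\calI^p$ be the space of $\Sp(2g,\RR)$-invariant $(p,p)$-forms on $\HH_g$. These spaces make up the cohomology ring of the Lagrangian Grassmannian, which is generated by the Chern forms of $\EE$. For $c$-dimensional subspaces $\Pi,\calN\subset S$, let $\pi$ be the orthogonal projection to $\calN$, and put
\[
J(\Pi,\calN)\coloneqq\int_{\Un(g)}\big|\det\big(\pi\colon A\Pi A^t\to\calN\big)\big|^2\,dA\,.
\]
Here the determinant is taken in orthonormal bases, and $dA$ is the Haar probability measure.

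\begin{lm}\label{lm:class}
Let $g\geq4$, and let $Z\subset X$ be irreducible of codimension $c\leq g-2$. The class $[Z]\in H^{2c}(X,\CC)$ is represented by a form $\theta\in\calI^c$ whose restriction to any tangent $c$-plane $\Pi$ is
\[
\theta|_\Pi=\Big(\frac1{\vol X}\int_{Z^\circ}J(\Pi,\calN_z)\,d\!\vol(z)\Big)\frac{\omega^c}{c!}\Big|_\Pi\,.
\]
\end{lm}
\begin{proof}
By Harris and Zucker \cite[Section 5]{HZ}, the map from $L^2$-cohomology to $H^{2c}(X)$ is a morphism of mixed Hodge structures onto the part of lowest weight. So $[Z]$ is represented by an $L^2$-harmonic $(c,c)$-form. The space of such forms is a sum of relative Lie algebra cohomology groups of representations in the discrete spectrum \cite{BC}.

By Vogan and Zuckerman \cite{VZ}, a non-trivial unitary representation with cohomology is attached to a Levi subgroup $L=\Sp(2g-2u,\RR)\times\prod\Un(p_i,q_i)$, where $u=\sum(p_i+q_i)\geq1$. Its cohomology lies in bidegrees $(R^++j,R^-+j)$ with $j\geq0$, where $R^++R^-$ is $N$ minus the complex dimension of the symmetric space of $L$. If $u=1$, then $\{R^+,R^-\}=\{g,0\}$. If $2\leq u\leq g$, then
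\[
R^++R^-\geq ug-\tbinom u2-\tfrac{u^2}4\geq2g-2\,.
\]
Neither case contributes to bidegree $(c,c)$. Hence $[Z]=[\theta]$ for some $\theta\in\calI^c$.

Let $d=N-c$ and $\psi\in\calI^d$. As $d>g(g-1)/2$, the form $\psi$ is a multiple of the top Chern form of $\EE$ \cite{vdG}. Moreover $c_g(\EE)$ vanishes on the components of $D$ \cite{CMOP}. Regard $\theta$ and $\psi$ as polynomials in the Chern classes of $\EE$ on $\ov X$. The class $[\ov Z]-\theta$ restricts to zero on $X$, so it is pushed forward from the components of $D$, and its product with $\psi$ is zero. By Section \ref{sec:level} this means that
\[
\int_Z\psi=\int_X\theta\wedge\psi\qquad\text{for all }\psi\in\calI^d\,.
\]
These identities determine $\theta$, because the pairing between $\calI^c$ and $\calI^d$ is perfect.

For $z\in Z^\circ$, let $\theta_z\in\calI^c$ be the $\Un(g)$-average of the volume form of $\calN_z$, pulled back by $\pi$. The ratio of $\theta_z\wedge\psi$ to the volume form of $X$ equals the ratio at $z$ of $\psi|_Z$ to the volume form of $Z$. So $\frac1{\vol X}\int_{Z^\circ}\theta_z\,d\!\vol(z)$ satisfies the same identities, and therefore equals $\theta$. Restricting it to $\Pi$ gives the formula.
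\end{proof}

\subsection{Block diagonal planes}
Let $g\geq100$ and $k=\lfloor g/20\rfloor$. Since $25k\geq g$, we can write $c=e_1+\dots+e_k$ with $0\leq e_i\leq25$. We call $\Pi\subset S$ {\em block diagonal} if $\Pi=\bigoplus\Pi_i$, where $\Pi_i$ has dimension $e_i$ and consists of matrices supported in the $i$-th diagonal block of size $20$.

\begin{lm}\label{lm:J}
Let $\Pi$ be block diagonal, of dimension $c\leq g$.
\begin{itemize}
\item[(i)] If all non-zero elements of $\calN$ have rank at least $40$, then $J(\Pi,\calN)>0$.
\item[(ii)] For every $\calN$ we have $J(\Pi,\calN)\leq C^gg^{-c}$.
\end{itemize}
\end{lm}
\begin{proof}
Let $A_i$ be the $i$-th block of $20$ columns of a $g\times g$ matrix $A$.

(i) The determinant of the map $\Pi\to\calN$, $v\mapsto\pi(AvA^t)$, is a polynomial in $A$. As $\Un(g)$ is Zariski dense in the space of all matrices, it suffices to show that this polynomial is non-zero. It vanishes at $A$ exactly when there is a non-zero $\xi$ in the conjugate space $\ov\calN$ such that $A_i^t\xi A_i$ annihilates $\Pi_i$ for all $i$.

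Fix $\xi$. Since its rank is at least $40$, the equation $A_i^t\xi A_i=0$ defines a locus of the expected codimension $\binom{21}2$, as one sees by counting isotropic subspaces. By homogeneity, all fibers of $A_i\mapsto A_i^t\xi A_i$ have at least this codimension. So the conditions attached to $\xi$ have codimension at least $\sum e_i=c$. As $\xi$ varies in a projective space of dimension $c-1$, a general $A$ satisfies them for no $\xi$.

(ii) By Hadamard's inequality, $J(\Pi,\calN)$ is at most the expectation of $\prod_i\prod_v|\pi(AvA^t)|^2$, where $v$ runs over an orthonormal basis of $\Pi_i$. We condition on $A_1,\dots,A_{i-1}$. By the Takagi decomposition of a unit vector $v\in\Pi_i$, the matrix $AvA^t$ is a combination of $20$ matrices $uu^t$ with coefficients at most $1$. Here each $u$ is uniformly distributed on the unit sphere of a subspace of dimension $g_i=g-20(i-1)$.

Write $u=x/|x|$, where $x$ is a standard complex Gaussian vector in that subspace. For a unit vector $t\in\calN$, the expectation of $|\langle xx^t,t\rangle|^{50}$ is at most $50!$. So the expectation of $|\pi(xx^t)|^{50}$ is at most $50!\,c^{25}$. The norm $|x|$ is independent of $u$, and the expectation of $|x|^{100}$ is at least $g_i^{50}$. It follows that $|\pi(AvA^t)|^2$ has conditional $L^{25}$-norm at most $Cc/g_i^2$.

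We apply H\"older's inequality within each block, beginning with the last one. Since $g_i\geq20(k-i+1)$, we obtain
\[
J(\Pi,\calN)\leq\prod_{i=1}^k\Big(\frac{Cc}{g_i^2}\Big)^{e_i}\leq\Big(\frac Cg\Big)^c\prod_{i=1}^k\Big(\frac g{g_i}\Big)^{50}\leq\Big(\frac Cg\Big)^c\Big(\frac{(g/20)^k}{k!}\Big)^{50}\leq C^gg^{-c}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:degree}]
The space $\calA_{20}$ contains a compact subvariety of dimension $25$, see \cite{GMST}. By taking hyperplane sections and resolutions we fix, once and for all, smooth projective varieties $Y_e$ of dimension $e=0,\dots,25$ with generically finite maps to the level $3$ cover of $\calA_{20}$.

Let $W=Y_{e_1}\times\dots\times Y_{e_k}$. Taking products of abelian varieties, with a constant factor of dimension $g-20k$, gives a map $\iota\colon W\to X$. Its general tangent planes are block diagonal, and $\int_W\iota^*\omega^c/c!=\prod\vol Y_{e_i}\leq C^g$.

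The number $\int_W\iota^*[Z]$ is an integer. By Theorem \ref{thm:rank}, for general $z\in Z$ the non-zero elements of $\calN_z$, which are the conjugates of the conormal vectors, have rank greater than $g-\sqrt{2g}>40$. So this integer is positive by Lemmas \ref{lm:class} and \ref{lm:J}(i). By Lemma \ref{lm:J}(ii),
\[
1\leq\int_W\iota^*\theta\leq C^gg^{-c}\,\frac{\vol Z}{\vol X}\leq C^gg^{-c}N^c\,\frac{\deg Z}{\deg X}\leq C^gg^c\,\frac{\deg Z}{\deg X}\,.\qedhere
\]
\end{proof}

\subsection{The second multiplicity estimate}
\begin{cor}\label{cor:mult2}
Let $g\geq100$ and $g/2\leq c\leq g-2$. Let $Z\subset X$ be an irreducible component of codimension $c$ of the common zero locus of modular forms $F_1,\dots,F_p$ of weight $a$. If all of them have multiplicity at least $m$ along $Z$, then $m\leq C_0^2\,g\,a$.
\end{cor}
\begin{proof}
The variety $Z$ is a component of the common zero locus of $c$ general linear combinations of the $F_i$, with intersection multiplicity at least $m^c$. The refined B\'ezout theorem \cite[Chapter 12]{fulton} on the Satake compactification gives $m^c\deg Z\leq a^c\deg X$. Now apply Proposition \ref{prop:degree}.
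\end{proof}

\section{Bounds for the higher moving slopes}\label{sec:moving}

\begin{proof}[Proof of Theorem \ref{thm:moving}]
Let $0\leq c'<c\leq g-2$ and $s>s^{(c')}$. By Lemma \ref{lm:first} there are cusp forms $F_1,\dots,F_p$ of some weight $a$ and of slope at most $s$ whose common zero locus has codimension greater than $c'$.

Suppose that there is a number $\Lambda$, independent of $s$, with the following property: along every irreducible subvariety $Z$ of codimension $c$, some $F_i$ has multiplicity at most $\Lambda a$. Every such $Z$ is Hodge generic. By Corollary \ref{cor:slope}, no such $Z$ lies in $B(s')$ when $s'>(1+2\Lambda/r(c))s$. Hence
\begin{equation}\label{eq:step}
s^{(c)}\leq\Big(1+\frac{2\Lambda}{r(c)}\Big)s^{(c')}\,.
\end{equation}

(i) Let $c\leq g-6$, and take $c'=\lfloor c/2\rfloor$. For $c'<j\leq c$ we have $w(j)\geq c(g-5-c)/(4g)$. So Corollary \ref{cor:mult1} allows us to take $\Lambda=4g/(g-5-c)$. Since $2c\leq2(g-6)\leq g^2/12$, we have $r(c)\geq2g/3$. Thus \eqref{eq:step} becomes
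\[
s^{(c)}\leq\Big(1+\frac{12}{g-5-c}\Big)s^{(\lfloor c/2\rfloor)}\,.
\]
After $\lfloor\log_2c\rfloor$ further halvings we reach $s^{(0)}=s_\Eff$. In each of these the codimension is at most $(g-6)/2$, and so the factor is at most $1+24/(g-4)$.

(ii) Since $s^{(g-2)}\leq12$ and $s_\Eff>0$, finitely many values of $g$ can be absorbed in the constant. So let $g\geq100$. By (i), the ratio $s^{(g-6)}/s_\Eff$ is bounded independently of $g$.

For $g-5\leq c\leq g-2$ take $c'=c-1$. An irreducible subvariety of codimension $c$ on which all the $F_i$ vanish is then a component of their common zero locus. So Corollary \ref{cor:mult2} allows us to take $\Lambda=C_0^2g$. Again $r(c)\geq2g/3$, and four applications of \eqref{eq:step} give
\[
s^{(g-2)}\leq(1+3C_0^2)^4\,s^{(g-6)}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jump}]
For $c\leq g-2$ we have $s_\Eff\leq s^{(c)}\leq s^{(g-2)}$. The first claim therefore follows from Theorem \ref{thm:moving}(ii), from \eqref{eq:BG}, and from Lemma \ref{lm:first}. The second follows from Theorem \ref{thm:moving}(i), in which both factors tend to $1$ as $g-c\to\infty$.
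\end{proof}

\section{Pluriharmonic differential operators}\label{sec:operator}

As in \cite{GIMS}, we obtain the operator from a pluriharmonic polynomial. In \cite{GIMS} the polynomial is written down explicitly. Here its existence will follow from an orthogonality argument.

\subsection{Polynomials and differential operators}
Let $\calP=\CC[R_1,\dots,R_n]$ be the ring of polynomials in $n$ symmetric $g\times g$ matrices. Substitute $R_h=X_hX_h^t$, where $X_h$ is a $g\times2a$ matrix of variables $x_{h;i\nu}$. Since $2a\geq g$, the fundamental theorems of invariant theory identify $\calP$ with the ring of $\mathrm O(2a)^n$-invariant polynomials in the $X_h$. An element of $\calP$ is {\em pluriharmonic} if it is annihilated by all the operators
\[
\Delta_{ij}=\sum_{h,\nu}\frac{\pa^2}{\pa x_{h;i\nu}\,\pa x_{h;j\nu}}\,.
\]

\begin{thm}[{Ibukiyama \cite[Theorem 2]{ibukiyama}}]\label{thm:ibu}
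Let $Q$ be a polynomial in $R_1,\dots,R_n$ with values in $\rho$. Assume that its components are pluriharmonic, and that $Q(AR_1A^t,\dots,AR_nA^t)=\rho(A)Q(R_1,\dots,R_n)$ for all $A\in\GL(g,\CC)$. If $F$ is a modular form of weight $a$, then
\[
\mathcal D_Q(F)(\tau)\coloneqq Q(\pa_{\tau_1},\dots,\pa_{\tau_n})\big(F(\tau_1)\cdots F(\tau_n)\big)\big|_{\tau_1=\dots=\tau_n=\tau}
\]
is a modular form of weight $\det^{na}\otimes\rho$.
\end{thm}

\subsection{Prescribing the balanced part}
Let $\calP_{\mathrm{har}}$ be the space of pluriharmonic polynomials that are homogeneous of total degree $nm$. Let $\calP_{\mathrm{bal}}$ be the space of polynomials that are homogeneous of degree $m$ in each $R_h$. Taking the component of multidegree $(m,\dots,m)$ defines a $\GL(g,\CC)$-equivariant map $\mathrm{pr}\colon\calP_{\mathrm{har}}\to\calP_{\mathrm{bal}}$.

\begin{lm}\label{lm:balanced}
If $n>N$, then $\mathrm{pr}$ is surjective. If $m=1$ and $n\geq2$, its image contains every element of $\calP_{\mathrm{bal}}$ that is symmetric in $R_1,\dots,R_n$.
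\end{lm}
\begin{proof}
We give the polynomials in the $X_h$ the Fischer inner product, for which $\pa/\pa x$ is adjoint to multiplication by $x$. Different multidegrees are orthogonal, so $\mathrm{pr}$ is the restriction of an orthogonal projection. The orthogonal complement of its image in $\calP_{\mathrm{bal}}$ therefore consists of the $Q\in\calP_{\mathrm{bal}}$ that are orthogonal to $\calP_{\mathrm{har}}$.

The adjoint of $\Delta_{ij}$ is multiplication by the $(i,j)$ entry of $R_1+\dots+R_n$, and both operators preserve $\calP$. So such a $Q$ lies in the ideal generated by these entries, and it vanishes whenever $\sum R_h=0$. As $Q$ is homogeneous in each $R_h$, it vanishes whenever $\sum t_hR_h=0$ with all $t_h\neq0$. By continuity it vanishes on every linearly dependent $n$-tuple.

If $n>N=\dim S$, all $n$-tuples are dependent, and so $Q=0$. If $m=1$, then $Q$ is multilinear and alternating. Permutations of the $R_h$ act unitarily, so for $n\geq2$ it is orthogonal to every symmetric polynomial.
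\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:operator}]
Let $\widetilde P$ be the symmetric $n$-linear map that polarizes $P$, and put $Q_0=\widetilde P(R_1^m,\dots,R_n^m)$. This polynomial is equivariant, its components are symmetric elements of $\calP_{\mathrm{bal}}$, and $\mathcal D_{Q_0}(F)=P(\pa^mF)$.

By Lemma \ref{lm:balanced}, these components lie in the image of $\mathrm{pr}$. Since $\GL(g,\CC)$ is reductive, $\mathrm{pr}$ has an equivariant section over its image. Applying it to $Q_0$ gives an equivariant pluriharmonic polynomial $Q$ of total degree $nm$ whose part of multidegree $(m,\dots,m)$ is $Q_0$. We set $\DIFF_{P,a}\coloneqq\mathcal D_Q$.

By Theorem \ref{thm:ibu}, $\DIFF_{P,a}(F)$ is a modular form of weight $\det^{na}\otimes\rho$. Its components are sums of products of $n$ derivatives of $F$, and differentiation does not enlarge the support of a Fourier expansion. Hence its vanishing order is at least $nb$, which proves (i).

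Every monomial of $Q-Q_0$ has degree less than $m$ in some $R_h$. The corresponding term of $\DIFF_{P,a}(F)$ contains a derivative of $F$ of order less than $m$, and so it vanishes wherever $F$ has multiplicity at least $m$. This proves (ii).
\end{proof}

\end{document}
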